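\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}

\DeclareMathOperator{\Ext}{Ext}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title[A Sharp Vanishing Theorem For Local Cohomology]{A Sharp Vanishing Theorem For Local Cohomology Modules Of Polynomial Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that an ideal $I$ of a polynomial ring $R$ over any field is generated in degrees at most $d$, and that its minimal primes have height at most $h$. We show that $H^i_I(R)=0$ for $i>d(h-1)+1$. The bound involves neither the number of variables nor the number of generators, and it is attained for all $d$ and $h$. In characteristic $p$ we also show that the associated primes of $H^i_I(R)$ have height at most $dh$. We deduce a Barth--Lefschetz theorem for projective varieties with arbitrary singularities, and a Chevalley--Warning theorem in which the codimension replaces the number of equations.
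\end{abstract}
\maketitle

In what follows $k$ is a field of any characteristic, $R=k[x_1,\dots,x_n]$, and $I=(f_1,\dots,f_s)$ is a nonzero proper ideal of $R$, not necessarily homogeneous. We fix positive integers $d_1\geqslant\dots\geqslant d_s$ with $\deg f_i\leqslant d_i$. The \emph{big height} $h$ of $I$ is the largest height of a minimal prime of $I$. Krull's theorem gives $h\leqslant s$, and we put
$$D=d_1+\dots+d_h,\qquad e=\gcd(d_1,\dots,d_h).$$
We prove two theorems.

\begin{theorem}\label{TV}
For every $R$-module $M$ and every $i>D-e+1$ we have $H^i_I(M)=0$. In particular, if $I$ is generated in degrees at most $d$, then
$$H^i_I(M)=0\quad\text{for all } i>d(h-1)+1.$$
\end{theorem}

\begin{theorem}\label{TA}
If $k$ has characteristic $p>0$, then for every $i$ the associated primes of $H^i_I(R)$ have height at most $D$.
\end{theorem}

Both bounds are attained when the degrees are equal. Take $h\geqslant2$ and $n=dh$, split the variables into $d$ blocks of size $h$, and let $I$ be the product of the $d$ ideals generated by the blocks. The complement of $V(I)$ is $(\mathbb A^h\setminus\{0\})^d$, so the K\"unneth formula gives
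$$H_I^{d(h-1)+1}(R)\cong H^{n}_{(x_1,\dots,x_n)}(R).$$
This module is nonzero and has an associated prime of height $dh$. In characteristic $0$, Theorem~\ref{TV} is sharp even for primes: the maximal minors of a generic $d\times(d+h-1)$ matrix generate a prime of height $h$ and cohomological dimension $d(h-1)+1$ \cite{BS}.

Y.~Zhang \cite{Z} proved Theorem~\ref{TA} with the sum of all $s$ degrees in place of $D$. That bound says nothing once $s\geqslant n$, while $D$ can still be small. We do not address the question, raised in \cite{Z}, about associated primes in characteristic $0$.

The standard general bounds on the cohomological dimension of $I$ are the number $s$ and Faltings' bound $n-\lfloor (n-1)/h\rfloor$ \cite{Fa}. The latter was refined by Huneke and Lyubeznik \cite{HL}; see \cite{Bat} for mixed characteristic. The existence of some bound in terms of $d$ and $h$ follows from the work of Ananyan and Hochster on Stillman's question \cite{AH}, because the minimal primes of $I$ are minimal over $h$ general linear combinations of the $f_i$. We know of no earlier general bound that is polynomial in $d$ and $h$. For squarefree monomial ideals, the bound $dh$ follows from Hochster's formula, the topological criterion for evasiveness \cite{KSS}, and the fact that the decision tree complexity of a Boolean function is at most the product of its two certificate complexities \cite{BW}. That case suggested Theorem~\ref{TV}. Counting only the $h$ largest degrees is familiar from the vanishing theorem of Bertram, Ein and Lazarsfeld for smooth varieties \cite{BEL}.

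Theorem~\ref{TV} is proved by a descent. We show that a class in $\Ext^j$ vanishes on the ideal generated by the forms of given degree and given weighted order along $V(I)$, provided that it vanishes after the degree is lowered by $j$ and the order by $D-e$. If $j>D-e$, the degree reaches zero first, and no forms remain. Each step uses the Frobenius trace, which is also the tool of \cite{Z}. The exponents that we obtain do not depend on $p$, and this lets us pass to characteristic $0$.

\medskip

We begin with notation. Let $S=k[x_0,\dots,x_n]$, and let $N=n+1$ be its dimension. Put
$$g_i=x_0^{d_i}f_i(x_1/x_0,\dots,x_n/x_0),\qquad \fa=(g_1,\dots,g_s),\qquad L=d_1\cdots d_s,$$
and let $\fb\subset S$ be the homogenization of $\sqrt I$. Then $\fb$ is a radical homogeneous ideal of big height $h$, and
$$\fa\subseteq\fb,\qquad x_0\fb\subseteq\sqrt{\fa}.$$
We identify $R$ with the degree zero part of $S_{x_0}$. Thus $S_{x_0}=R[x_0^{\pm1}]$, $\fa S_{x_0}=IS_{x_0}$ and $\fb S_{x_0}=\sqrt I\,S_{x_0}$. The symbolic power $\fb^{(r)}$ is the intersection of the ideals $\fp^rS_\fp\cap S$ over the minimal primes $\fp$ of $\fb$.

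\emph{Until the end of the proof of Proposition~\ref{PV}, the field $k$ is perfect of characteristic $p>0$.} The letter $q$ denotes a power of $p$. Every $g\in S$ can be written uniquely as $\sum_\alpha c_\alpha^q\,x^\alpha$, where $c_\alpha\in S$ and $\alpha\in\{0,\dots,q-1\}^N$. The trace $T=T_q$ sends $g$ to $c_{\overline{q-1}}$, where $\overline{q-1}=(q-1,\dots,q-1)$. It is additive, takes forms to forms, and satisfies
\begin{equation}\label{lin}
T(r^qg)=rT(g).
\end{equation}
Hence it takes homogeneous ideals to homogeneous ideals.

For a graded $S$-module $M$, define a graded $S$-module $\Phi_q(M)$ by
$$\Phi_q(M)_t=M_{q(t+N)-N}\quad(t\in\mathbb Z),$$
with $r\in S$ acting as multiplication by $r^q$. The functor $\Phi_q$ is exact, and $T$ restricts to an $S$-linear map $\Phi_q(S)\to S$ of degree zero.

Call a finitely generated graded $S$-module \emph{$a$-bounded} if it has a finite graded free resolution in which \emph{every} term is generated in degrees at most $a$. Factorizations through such modules are always by $S$-linear maps of degree zero.

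The ideals $T(B^{\lceil qa/b\rceil})$ in the next lemma are, for large $q$, test ideals in the description of \cite{BMS}. The lemma serves as a substitute for Nadel vanishing. Its first step is the argument of \cite{CHT,Ko} for the linear growth of the regularity of powers.

\begin{lemma}\label{LF}
Let $a,b$ be positive integers, and let $B\subset S$ be generated by forms of degree at most $b$. For all large $q$ we have $B^{\lceil a/b\rceil}\subseteq T(B^{\lceil qa/b\rceil})$, and this inclusion factors through an $a$-bounded module.
\end{lemma}

\begin{proof}
The Rees algebra $\bigoplus_tB^t$ is a bigraded quotient of a polynomial ring $S[y_1,\dots,y_v]$, where $x_i$ has bidegree $(1,0)$ and $y_i$ has bidegree $(b_i,1)$ with $b_i\leqslant b$. Choose a finite bigraded free resolution of it. The part of second degree $t$ is a graded free resolution of $B^t$ over $S$. So there is a constant $c$ such that $B^t$ is $(bt+c)$-bounded for all $t$.

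The module $\Phi_q(S(-\beta))$ is free. A basis consists of the $x^\alpha$ with $0\leqslant\alpha_i<q$ and $|\alpha|+\beta+N\equiv0\pmod q$. Such a basis element has degree
$$\frac{|\alpha|+\beta+N}{q}-N\leqslant\frac{N(q-1)+\beta+N}{q}-N=\frac{\beta}{q}.$$
Let $C=\Phi_q(B^{\lceil qa/b\rceil})$. By exactness, $C$ has a finite free resolution with all generators in degrees at most $a+(b+c)/q$. These degrees are integers, so $C$ is $a$-bounded when $q>b+c$.

The map $g\mapsto(x_0\cdots x_n)^{q-1}g^q$ sends $B^{\lceil a/b\rceil}$ into $C$. It is $S$-linear of degree zero, and its composition with $T:C\to T(B^{\lceil qa/b\rceil})$ sends $g$ to $g$.
\end{proof}

Next we need an order of vanishing along $V(\fb)$ in which $g_i$ counts at least $d_i$. When all $d_i$ equal $d$, one can take $G_m=\fb^{(\lceil m/d\rceil)}$ below. The lemma is then the standard estimate for the test ideal of a symbolic power, the analogue of an estimate for multiplier ideals in \cite{ELS}.

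\begin{lemma}\label{LG}
There are homogeneous ideals $G_m\subseteq S$, $m\geqslant1$, such that
\begin{enumerate}
\item[(a)] $G_mG_{m'}\subseteq G_{m+m'}$ for all $m,m'$, and $g_i\in G_{d_i}$ for $1\leqslant i\leqslant s$;
\item[(b)] $G_m\subseteq\fb^{(\lceil m/d_1\rceil)}$;
\item[(c)] $T(G_{qm})\subseteq G_{m-D+e}$ for all $q$ and all multiples $m\geqslant D$ of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fp$ be a minimal prime of $\fb$, of height $c\leqslant h$. Put $A=S_\fp$ and $\fn=\fp A$, and let $z_1,\dots,z_c$ generate $\fn$. Adjoin an indeterminate $u$, and let $A'$ be the localization of $A[u]$ at $\fn A[u]$. The elements
$$y_i=g_i+uz_i\qquad(1\leqslant i\leqslant c)$$
generate $\fn A'$, since they are obtained from the $z_i$ by a matrix whose determinant is a monic polynomial in $u$. Let $W_m\subseteq A'$ be generated by the monomials $y^\alpha$ with $\sum d_i\alpha_i\geqslant m$. Define an ideal of $A$ by
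$$G_m^\fp=\{g(0): g(u)\in A[u]\cap W_m\}.$$
We first prove the three properties for these ideals.

Clearly $G_m^\fp G_{m'}^\fp\subseteq G_{m+m'}^\fp$. For $i\leqslant c$ we have $g_i=y_i(0)\in G^\fp_{d_i}$. For $i>c$ we have $g_i\in\fn A'\subseteq W_{d_c}\subseteq W_{d_i}$, so again $g_i\in G^\fp_{d_i}$.

Let $r=\lceil m/d_1\rceil$. Then $W_m\subseteq\fn^rA'$. Since $\fn^rA[u]$ is primary to $\fn A[u]$, we get $A[u]\cap W_m\subseteq\fn^rA[u]$. Therefore $G_m^\fp\subseteq\fn^r$.

Now let $m\geqslant D$ be a multiple of $e$, and suppose that $\sum d_i\alpha_i\geqslant qm$. Write $\alpha_i=q\beta_i+\gamma_i$ with $0\leqslant\gamma_i<q$. Then $\sum d_i\beta_i>m-D$. Both sides are multiples of $e$, so $\sum d_i\beta_i\geqslant m-D+e$. Thus
$$W_{qm}\subseteq (W_{m-D+e})^{[q]}.$$
Extend $T$ to $A$ by $T(g/w)=T(gw^{q-1})/w$, then to $A[u]$ by
$$T\Big(\sum_ia_iu^i\Big)=\sum_iT(a_{qi})u^i,$$
and then to $A'$ by the same rule for fractions. All these maps are additive and satisfy \eqref{lin}, so $T(W_{qm})\subseteq W_{m-D+e}$. On $A[u]$ the map $T$ commutes with setting $u=0$. Hence $T(G^\fp_{qm})\subseteq G^\fp_{m-D+e}$.

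Finally, let $G_m$ be the $k$-span of the forms of $S$ that lie in $G_m^\fp$ for every minimal prime $\fp$ of $\fb$. It is a homogeneous ideal. Properties (a)--(c) can be checked on forms, where they follow from the above.
\end{proof}

\begin{proposition}\label{PV}
Let $j>D-e$ and $r\geqslant1$. For every $S$-module $M$, the restriction map
$$\Ext^j_S(\fb^{(r)},M)\longrightarrow\Ext^j_S(\fa^{sjLr},M)$$
is zero.
\end{proposition}

\begin{proof}
Put $\nu=Lr$. For $0\leqslant t\leqslant\nu$ let
$$a_t=j\nu-tj,\qquad m_t=j\nu-t(D-e),$$
and let $B_t$ be the ideal generated by the forms in $G_{m_t}$ of degree at most $a_t$. Each $m_t$ is a multiple of $e$. Since $j>D-e$, we have $m_t\geqslant\nu\geqslant rd_1$. So Lemma~\ref{LG}(b) gives
$$B_t\subseteq G_{m_t}\subseteq\fb^{(r)}.$$
In particular $B_\nu=0$, because $a_\nu=0$ and $\fb^{(r)}$ is a proper ideal. At the other end, $B_0$ contains every $g_i^{j\nu/d_i}$ by Lemma~\ref{LG}(a), and hence contains $\fa^{sj\nu}$.

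Fix $\eta\in\Ext^j_S(\fb^{(r)},M)$. We show by descending induction on $t$ that $\eta$ restricts to zero on $B_t$. The case $t=\nu$ is trivial, and the case $t=0$ proves the proposition.

Let $t<\nu$, and suppose that $\eta$ restricts to zero on $B_{t+1}$. Write $G=G_{m_{t+1}}$ and $Q=G/B_{t+1}$. By the long exact sequence, the restriction of $\eta$ to $G$ is the image of a class in $\Ext^j_S(Q,M)$.

Since $m_t=m_{t+1}+D-e\geqslant D$, Lemma~\ref{LG} gives $T(B_t^q)\subseteq T(G_{qm_t})\subseteq G$. By Lemma~\ref{LF} with $a=b=a_t$, the ideal $B_t$ lies in $G$, and the inclusion factors as
$$B_t\longrightarrow C\longrightarrow G$$
with $C$ an $a_t$-bounded module. It therefore suffices to show that the composite $C\to G\to Q$ induces zero on $\Ext^j_S(-,M)$.

By the definition of $B_{t+1}$, the module $Q$ is zero in degrees at most $a_{t+1}=a_t-j$. The least degree of a generator rises by at least one at each step of a minimal resolution. So the $j$-th term of the minimal graded free resolution of $Q$ is zero in degrees at most $a_t$. On the other hand, $C$ has a graded free resolution whose $j$-th term is generated in degrees at most $a_t$. Lift $C\to Q$ to a degree zero map between these resolutions. Its $j$-th component is zero, and hence so is the induced map on $\Ext^j_S(-,M)$.
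\end{proof}

\begin{proof}[Proof of Theorem~\ref{TV}]
The cohomological dimension of $I$ is attained on $R$, so we may take $M=R$. Passing to the algebraic closure of $k$ is faithfully flat and preserves $h$, so we may assume that $k$ is algebraically closed. Let $j=i-1$. Then $j>D-e\geqslant0$, and
$$H^i_I(R)=\varinjlim_r\Ext^j_R(I^r,R).$$
Put $J=\sqrt I$, choose $c\geqslant1$ with $J^c\subseteq I$, and set $\kappa=sjLhc$. We prove that the map
\begin{equation}\label{zero}
\Ext^j_R(I^r,R)\longrightarrow\Ext^j_R(I^{\kappa r},R)
\end{equation}
is zero for every $r\geqslant1$.

We first do so over an arbitrary perfect field of characteristic $p$. Hochster and Huneke \cite[Theorem 1.1]{HH} proved that a radical ideal $\fb$ of big height $h$, in a regular ring containing a field, satisfies $\fb^{(ht)}\subseteq\fb^t$ for all $t\geqslant1$. Hence
$$I^{\kappa r}S_{x_0}=\fa^{\kappa r}S_{x_0}\subseteq\fb^{(hcr)}S_{x_0}\subseteq J^{cr}S_{x_0}\subseteq I^rS_{x_0}.$$
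By Proposition~\ref{PV}, with $hcr$ in place of $r$, the first inclusion induces zero on $\Ext^j_{S_{x_0}}(-,S_{x_0})$. As $S_{x_0}$ is faithfully flat over $R$, the map \eqref{zero} is zero.

Now let $k$ have characteristic $0$, and fix $r$. Choose a finitely generated $\mathbb Z$-subalgebra $A\subset k$ and ideals $I_A=(f_1,\dots,f_s)$ and $J_A$ of $R_A=A[x_1,\dots,x_n]$ which extend to $I$ and $J$ and satisfy $J_A^c\subseteq I_A\subseteq J_A$. Let $\rho$ be the analogue of \eqref{zero} for $I_A\subset R_A$. After inverting a nonzero element of $A$, we may assume the following.
\begin{enumerate}
\item[(i)] Every fiber of $R_A/J_A$ over $A$ is reduced, and the set of dimensions of its irreducible components is the same as for $R/J$. This is the constructibility of these properties \cite[\S9]{EGA}.
\item[(ii)] The image $E$ of $\rho$ and the cokernel of $\rho$ are free over $A$, and $\rho\otimes_AA/\mu$ is the map \eqref{zero} for the reduction of $I_A$, for every maximal ideal $\mu$ of $A$. This follows from generic freeness, as only the two powers $I_A^r$ and $I_A^{\kappa r}$ are involved.
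\end{enumerate}
Pick a maximal ideal $\mu$ of $A$. The field $A/\mu$ is finite, hence perfect. By (i), the reduction of $I_A$ has big height $h$, and its radical is the reduction of $J_A$. So the same numbers $d_i$, $c$ and $\kappa$ serve for it, and $\rho\otimes_AA/\mu=0$ by the first case. By (ii) we get $E\otimes_AA/\mu=0$, and so $E=0$. Flat base change from $A$ to $k$ shows that \eqref{zero} is zero.

The last assertion of the theorem is the case $d_1=\dots=d_s=d$.
\end{proof}

Theorem~\ref{TA} needs only one application of the two lemmas.

\begin{proposition}\label{PB}
Let $k$ be perfect of characteristic $p$. For some $m\geqslant1$, the inclusion $\fa^m\subseteq\fb$ factors through a $D$-bounded module $C$.
\end{proposition}

\begin{proof}
The ideal $B=(g_1^{L/d_1},\dots,g_s^{L/d_s})$ is generated in degree $L$, lies in $G_L$, and contains a power of $\fa$. By Lemma~\ref{LG},
$$T(B^{\lceil qD/L\rceil})\subseteq T(G_{L\lceil qD/L\rceil})\subseteq T(G_{qD})\subseteq G_e\subseteq\fb,$$
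where we use that the $G_m$ decrease with $m$, as is clear from their construction. Now apply Lemma~\ref{LF} with $a=D$ and $b=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TA}]
Extending $k$ to its algebraic closure does not change the set of heights of the associated primes, so let $k$ be algebraically closed. We may assume $i\geqslant1$, since $H^0_I(R)=0$. Put $H=H^i_\fa(S)$, and let $M_q\subseteq H$ be the image of $\Ext^i_S(S/\fb^{[q]},S)$. The graded submodules $M_q$ increase with $q$, and their union is the image of $H^i_\fb(S)\to H$. This last map becomes an isomorphism when $x_0$ is inverted.

The connecting map $\Ext^{i-1}_S(\fb,S)\to\Ext^i_S(S/\fb,S)$ is onto. Its composition with the map to $H$ factors through $\Ext^{i-1}_S(\fa^m,S)$ for every $m\geqslant1$. So $M_1$ is a subquotient of $\Ext^{i-1}_S(C,S)$, with $C$ as in Proposition~\ref{PB}. Since $C$ is $D$-bounded,
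\begin{equation}\label{low}
(M_1)_t=0\quad\text{for } t<-D.
\end{equation}

Let $P$ be an associated prime of $H^i_I(R)$, of height $c$. Since $H_{x_0}=H^i_I(R)[x_0^{\pm1}]$, the homogenization $\fp$ of $P$ is the annihilator of a homogeneous element $y\in H$. The prime $\fp$ has height $c$ and does not contain $x_0$. Multiplying $y$ by a power of $x_0$, we may assume that $y\in M_q$ for all large $q$. The variable $x_0$ plays no further special role. After a linear change of coordinates, $S/\fp$ is finite over the polynomial ring $S'$ in the first $N-c$ variables. Choose homogeneous elements $z_1,\dots,z_v$ which generate $Sy$ over $S'$.

We now use the $F$-module structure of $H$ \cite{Ly}. Let $F^*$ denote base change along the $q$-th power map of $S$. By flatness, $F^*\Ext^i_S(S/K,S)\cong\Ext^i_S(S/K^{[q]},S)$, naturally in the ideal $K$. Taking the limit over the powers of $\fa$ identifies $F^*H$ with $H$, and $F^*M_1$ with $M_q$. Here $r\otimes w$ has degree $\deg r+q\deg w$. Thus each $z\in M_q$ can be written uniquely as
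$$z=\sum_{\alpha\in\{0,\dots,q-1\}^N}x^\alpha\otimes w_\alpha,\qquad w_\alpha\in M_1.$$
As in \cite{Z}, put $\psi(z)=w_{\overline{q-1}}$. The map $\psi:M_q\to M_1$ is additive, and
$$\psi(r^qz)=r\psi(z),\qquad w_\alpha=\psi\big(x^{\overline{q-1}-\alpha}z\big).$$

Let $q$ be large. Since $y\neq0$, the second formula shows that $\psi(Sy)\neq0$. By the first formula and the perfectness of $k$, there are an index $l$ and a monomial $x^\beta\in S'$, with all exponents less than $q$, such that $\psi(x^\beta z_l)\neq0$. Since $|\beta|\leqslant(N-c)(q-1)$, it follows from \eqref{low} that
$$-D\leqslant\deg\psi(x^\beta z_l)=\frac{|\beta|+\deg z_l-N(q-1)}{q}\leqslant\frac{\deg z_l-c(q-1)}{q}.$$
The elements $z_1,\dots,z_v$ do not depend on $q$. Letting $q\to\infty$ gives $c\leqslant D$.
\end{proof}

We turn to consequences. Barth \cite{Ba} proved that a smooth subvariety $X\subset\PP^n_{\mathbb C}$ of codimension $h$ satisfies $H^i(\PP^n,X;\mathbb Q)=0$ for $i\leqslant n-2h+1$. For singular $X$ this fails in general. Theorem~\ref{TV} shows that a bound on the degrees of the equations can replace all hypotheses on the singularities.

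\begin{corollary}\label{CB}
Let $X\subsetneq\PP^n_{\mathbb C}$ be the nonempty common zero set of any number of forms of degree at most $d$. If every irreducible component of $X$ has codimension at most $h$, then
$$H^i(\PP^n,X;\mathbb Q)=0\quad\text{for } i<n-d(h-1).$$
\end{corollary}

\begin{proof}
Let $U=\PP^n\setminus X$. Theorem~\ref{TV}, applied to the ideal generated by the forms, gives $H^j(U,\mathcal F)=0$ for every coherent sheaf $\mathcal F$ and every $j>d(h-1)$. The algebraic de Rham complex of $U$ computes its complex cohomology \cite{Gr}, so $H^l(U;\mathbb C)=0$ for $l>n+d(h-1)$. By Poincar\'e duality, $H^i(\PP^n,X;\mathbb Q)=H^i_c(U;\mathbb Q)$ is dual to $H^{2n-i}(U;\mathbb Q)$.
\end{proof}

For $d=2$ this is exactly Barth's range. So Barth's theorem holds for every intersection of quadrics, however singular or reducible.

The Chevalley--Warning theorem has the hypothesis $n>d_1+\dots+d_s$. Proposition~\ref{PB} shows that the first $h$ terms of this sum are enough.

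\begin{corollary}\label{CW}
Let $k$ be a finite field of characteristic $p$. If $n>d_1+\dots+d_h$, then the number of common zeros of $f_1,\dots,f_s$ in $k^n$ is divisible by $p$.
\end{corollary}

\begin{proof}
Let $Y\subset\PP^n_k$ be defined by $x_0\fb$, and let $\mathcal I$ be its ideal sheaf. The set $Y(k)$ is the disjoint union of the common zeros in $k^n$ and the $k$-points of the hyperplane at infinity. So we must show that $\#Y(k)\equiv1\pmod p$. Let $\sigma$ be the map that raises functions to the power $|k|$. Fulton's trace formula \cite{Fu} states that
$$\#Y(k)=\sum_i(-1)^i\operatorname{tr}\big(\sigma\mid H^i(Y,\mathcal O_Y)\big)\quad\text{in } k.$$
The corresponding sum for $\PP^n$ is $1$. It therefore suffices to show that $\sigma$ is nilpotent on each $H^i(\PP^n,\mathcal I)$. For $i=0$ this group is zero, so let $i>0$.

Take $m$ and $C$ from Proposition~\ref{PB}. Since $x_0\fb\subseteq\sqrt\fa$, a high power of $\sigma$ maps $\mathcal I$ into the sheaf associated with $x_0\fa^m$. The inclusion of that sheaf in $\mathcal I$ factors through $\widetilde C(-1)$. Now $\widetilde C(-1)$ has a finite resolution by sums of line bundles $\mathcal O(t)$ with $t\geqslant-D-1\geqslant-n$. These have no higher cohomology, so $H^i(\PP^n,\widetilde C(-1))=0$. Hence that power of $\sigma$ is zero on $H^i(\PP^n,\mathcal I)$.
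\end{proof}

The product ideal described after Theorem~\ref{TA} shows that the hypothesis cannot be weakened to $n\geqslant D$: the number of points of $k^{dh}$ outside its zero set is $(|k|^h-1)^d$.

The question posed in \cite{Z} would have bounded the projective dimension of $R/I$ by $\sum\deg f_i$. McCullough \cite{Mc} showed that no such inequality holds in general. For $F$-pure, Du Bois and Stanley--Reisner rings, however, all the maps $\Ext^i_R(R/I,R)\to H^i_I(R)$ are injective, and so the projective dimension is at most $s$; see \cite[Section 2]{DDM} and the references there. For these rings the number of generators can be left out of the bound.

\begin{corollary}
Suppose that $\Ext^i_R(R/I,R)\to H^i_I(R)$ is injective for all $i$. If $I$ is generated in degrees at most $d$, then $\operatorname{proj.dim}R/I\leqslant d(h-1)+1$.
\end{corollary}

\begin{proof}
The projective dimension is the largest $i$ with $\Ext^i_R(R/I,R)\neq0$. Apply Theorem~\ref{TV}.
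\end{proof}

Our proof of Theorem~\ref{TV} produces no equations, and the proof of Corollary~\ref{CB} does not see torsion. We do not know the answer to the following.

\begin{question}
If $I$ is generated in degrees at most $d$, is $\sqrt I$ the radical of an ideal with $d(h-1)+1$ generators? Does Corollary~\ref{CB} hold with integer coefficients?
\end{question}

\begin{thebibliography}{DDM}

\bibitem[AH]{AH} T.~Ananyan and M.~Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem[Ba]{Ba} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970), 951--967.

\bibitem[Bat]{Bat} M.~Batavia, \emph{Vanishing of local cohomology in unramified mixed characteristic}, arXiv:2602.22191.

\bibitem[BEL]{BEL} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

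\bibitem[BMS]{BMS} M.~Blickle, M.~Musta\c{t}\u{a} and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008), 43--61.

\bibitem[BS]{BS} W.~Bruns and R.~Schw\"anzl, \emph{The number of equations defining a determinantal variety}, Bull. London Math. Soc. \textbf{22} (1990), 439--445.

\bibitem[BW]{BW} H.~Buhrman and R.~de Wolf, \emph{Complexity measures and decision tree complexity: a survey}, Theoret. Comput. Sci. \textbf{288} (2002), 21--43.

\bibitem[CHT]{CHT} S.~D.~Cutkosky, J.~Herzog and N.~V.~Trung, \emph{Asymptotic behaviour of the Castelnuovo--Mumford regularity}, Compositio Math. \textbf{118} (1999), 243--261.

\bibitem[DDM]{DDM} H.~Dao, A.~De Stefani and L.~Ma, \emph{Cohomologically full rings}, arXiv:1806.00536.

\bibitem[ELS]{ELS} L.~Ein, R.~Lazarsfeld and K.~E.~Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144} (2001), 241--252.

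\bibitem[Fa]{Fa} G.~Faltings, \emph{\"Uber lokale Kohomologiegruppen hoher Ordnung}, J. Reine Angew. Math. \textbf{313} (1980), 43--51.

\bibitem[Fu]{Fu} W.~Fulton, \emph{A fixed point formula for varieties over finite fields}, Math. Scand. \textbf{42} (1978), 189--196.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[Gr]{Gr} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.

\bibitem[HH]{HH} M.~Hochster and C.~Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem[HL]{HL} C.~Huneke and G.~Lyubeznik, \emph{On the vanishing of local cohomology modules}, Invent. Math. \textbf{102} (1990), 73--93.

\bibitem[KSS]{KSS} J.~Kahn, M.~Saks and D.~Sturtevant, \emph{A topological approach to evasiveness}, Combinatorica \textbf{4} (1984), 297--306.

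\bibitem[Ko]{Ko} V.~Kodiyalam, \emph{Asymptotic behaviour of Castelnuovo--Mumford regularity}, Proc. Amer. Math. Soc. \textbf{128} (2000), 407--411.

\bibitem[Ly]{Ly} G.~Lyubeznik, \emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$}, J. Reine Angew. Math. \textbf{491} (1997), 65--130.

\bibitem[Mc]{Mc} J.~McCullough, \emph{A family of ideals with few generators in low degree and large projective dimension}, Proc. Amer. Math. Soc. \textbf{139} (2011), 2017--2023.

\bibitem[Z]{Z} Y.~Zhang, \emph{A property of local cohomology modules of polynomial rings}, arXiv preprint, January 2010.

\end{thebibliography}

\end{document}
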